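\documentclass[a4paper]{amsart}
\usepackage{amssymb, enumerate, mathtools}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\renewcommand{\AA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\AF}{\mathrm{AF}}
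\newcommand{\Asai}{\mathrm{Asai}}
\newcommand{\imp}{\mathrm{imp}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
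\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lcorollary}[ltheorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{The \'etale regulator on $K_1$ of a Hilbert modular surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Hilbert newform of parallel weight $2$ over a real quadratic field which is neither of CM type nor a twist of a base-change. At ordinary primes, split or inert, we prove that its \'etale Asai--Flach class is non-zero if and only if its Beilinson regulator is non-zero, and that such classes span the Bloch--Kato Selmer group. The proof uses no $p$-adic $L$-functions. It shows that these classes govern the obstruction to deforming a Siegel modular form of weight $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

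Most known Euler systems are obtained by applying the $p$-adic \'etale regulator to explicit classes in motivic cohomology. The complex regulator of such a class is typically a non-zero derivative of an $L$-function, and the conjectures of Bloch and Kato \cite[Conjecture 5.3]{BK} then predict that the \'etale class is non-zero as well. For units, or for points on abelian varieties, this follows from finite generation. For $K_1$ of a surface finite generation is unknown, and nothing in the construction prevents the class from being infinitely $p$-divisible.

Lei, Loeffler and Zerbes \cite{LLZ} met this difficulty in constructing an Euler system for Hilbert modular surfaces from the classes of Ramakrishnan \cite{Ram} and Kings. Their non-vanishing theorem assumes the Bloch--Kato conjecture, and in \S5.5 of \emph{op.cit.} they explain the obstacle in the basic case of weight $(2,2)$. Numerical evidence for non-vanishing was given in \cite{LSZ}. Grossi, Loeffler and Zerbes \cite{GLZ} have since proved an explicit reciprocity law at split ordinary primes. Such a law can show that a $p$-adic family of classes is non-zero, but it does not decide whether a given motivic member of the family vanishes. It also needs critical $L$-values, and in parallel weight there are none.

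In this paper we prove the non-vanishing in weight $(2,2)$. Let $F$ be a real quadratic field, with discriminant $D$ and non-trivial automorphism $\sigma$. Let $\cF$ be a Hilbert newform over $F$ of weight $(2,2)$, level $\fN$ and trivial character, with Hecke eigenvalues $a_\fl$ in a number field $L$. Let $v \mid p$ be a place of $L$, and $M = M_{L_v}(\cF)$ the $4$-dimensional Asai representation. We assume throughout:
\begin{enumerate}
\item[(H1)] $\cF$ is not of CM type, and $\cF^\sigma$ is not a twist of $\cF$.
\item[(H2)] $p \nmid 6D\Nm(\fN)$, and $a_\fp$ is a unit at $v$ for each $\fp \mid p$. If $p = \fp\bar\fp$ is split, then $a_\fp \ne a_{\bar\fp}$.
\end{enumerate}
Let $\cF'$ be any eigenform with associated newform $\cF$, of a level $\fN'$ such that $U_1(\fN')$ is sufficiently small; we allow $p \mid \fN'$. We write $\AF^{[\cF',0]}_{\et} \in H^1(\QQ, M^*)$ for its Asai--Flach class, and $L^{\imp}_{\Asai}(\cF', s)$ for its imprimitive Asai $L$-function, which vanishes at $s = 1$ \cite[\S\S4.4, 5.1]{LLZ}.

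\begin{ltheorem}\label{thmA}
The class $\AF^{[\cF',0]}_{\et}$ is non-zero if and only if $\frac{d}{ds}L^{\imp}_{\Asai}(\cF', s)|_{s=1} \ne 0$.
\end{ltheorem}

We also obtain the surjectivity predicted by Bloch and Kato, in the following form.

\begin{ltheorem}\label{thmB}
The image of the \'etale regulator
\[ H^3_{\mot}\left(Y_1(\fN'), \QQ(2)\right) \otimes L_v \to H^1(\QQ, M^*) \]
contains the Selmer group $H^1_{\mathrm f}(\QQ, M^*)$. More precisely, this Selmer group is a line, spanned by the classes of modular units on Hirzebruch--Zagier curves.
\end{ltheorem}

\begin{lcorollary}\label{corC}
Suppose $\fN$ is square-free and prime to $\fN^\sigma$, and $U_1(\fN)$ is sufficiently small. Then $\AF^{[\cF,0]}_{\et} \ne 0$, so the Euler system of \cite{LLZ} attached to $\cF$ is non-trivial. If $p$ is split, the Iwasawa cohomology class attached in \emph{op.cit.} to the ordinary $p$-stabilisation of $\cF$ is also non-zero.
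\end{lcorollary}

For example, take a non-CM elliptic curve over $F$ which is not geometrically isogenous to its conjugate. It is modular \cite{FLS}, (H1) holds, and by Chebotarev's theorem (H2) holds for a set of primes of density $1$.

The proof passes through the Yoshida lift $\theta$ of $\cF$, a Siegel modular form of weight $2$ whose Hecke eigenvalues occur in both $H^0$ and $H^1$ of coherent cohomology. For a prime $q \equiv 1 \bmod p^n$ inert in $F$, a derived Hecke operator sends $\theta$ to a class in $H^1$ modulo $p^n$. We define linear forms on $H^1$ by multiplying Fourier--Jacobi coefficients by unary theta series, and evaluate them twice. Over $\CC$ they give Beilinson regulators, so they detect the relevant part of $H^1$ (\S\ref{sect:complex}). On the derived Hecke translate of $\theta$ they give reductions of Asai--Flach classes modulo $q$ (\S\ref{sect:derived}). So if the Asai--Flach classes vanish at $q$, then $\theta$ has a first-order deformation ramified at $q$ (\S\ref{sect:deform}). By global duality, the whole Selmer group then vanishes at $q$, and varying $q$ gives the theorems.

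\begin{remark*}
Derived Hecke operators and their relation to Taylor--Wiles deformations are due to Venkatesh \cite{Ven}, Harris--Venkatesh \cite{HV} and Calegari--Geraghty \cite{CG}. Our computation modulo $q$ is modelled on the work of Darmon, Harris, Rotger and Venkatesh \cite{DHRV} on dihedral forms of weight one, and uses their formula for the Shimura class, which builds on \cite{Lec}. Horawa and Prasanna \cite{HP} related Ramakrishnan's classes to the $H^1$ of Yoshida lifts at the archimedean place. Supersingular curves are used in a similar way by Liu \cite{Liu}, and we handle denominators as Newton and Thorne do in \cite{NT}.

Like \cite{BCGP}, we use Arthur's classification for $\GSp_4$ \cite{GT}, and so inherit its dependence on the twisted weighted fundamental lemma. We do not treat higher weights or non-ordinary primes. Nor do we prove that the localisation of the class at $p$ is non-zero, or that the regulator is injective on all of motivic cohomology.
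\end{remark*}

\section{Setup and notations}

\subsection{Groups and Galois representations}

We put $G = \Res_{F/\QQ}\GL_2$ and $H = \GL_2$, and let $G^* \subset G$ be the subgroup with rational determinant. As in \cite{LLZ}, the Shimura varieties of $G$, $G^*$ and $H$ are written $Y(U)$, $Y^*(U)$ and $Y_\QQ(U)$, and $\iota$ denotes the maps induced by the inclusion of $H$. Let $\pi$ be the automorphic representation generated by $\cF$. We write $e(x) = \exp(2\pi i x)$, and $[\mathcal G] = \mathcal G(\QQ)\backslash \mathcal G(\AA)$ for an algebraic group $\mathcal G$.

We fix an isomorphism $\CC \cong \QQbar_p$ inducing $v$. Let $E$ be a finite extension of $L_v$, which we shall enlarge finitely many times. Let $\cO$ be its ring of integers, and $\cO_n = \cO/p^n$.

Let $\rho: G_F \to \GL_2(\cO)$ be the standard representation of $\cF$. Its determinant is $\cyc^{-1}$, where $\cyc$ is the cyclotomic character, and its tensor induction is $M$. Put
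\[ r = \Ind_F^\QQ \rho : G_\QQ \to \GSp_4(\cO), \qquad W = M(1), \]
where $r$ has similitude $\cyc^{-1}$. Then $M^* = W(1)$. The adjoint representation $\mathfrak{sp}_4$ of $r$ is $\Ind(\operatorname{ad}^0\rho) \oplus W$, with $W$ consisting of the elements which interchange the two summands of $r|_{G_F}$.

By (H1), the Zariski closure of $r(G_{F(\mu_{p^\infty})})$ is $\SL_2 \times \SL_2$ (cf.~\cite[\S9.4]{LLZ}). Hence $M$ remains absolutely irreducible on every open subgroup of $G_\QQ$, and $r(G_\QQ)$ contains a scalar of infinite order.

\subsection{Regular elements}

\begin{definition}
An element $\gamma \in G_\QQ$ is \emph{regular} if $\cyc(\gamma) = 1$, $\gamma \notin G_F$, and the eigenvalues $a^{\pm 1}$ of $\rho(\gamma^2)$ are not roots of unity. A class $c \in H^1(\QQ, M^*)$ \emph{vanishes at $\gamma$} if $c(\gamma) \in (\gamma - 1)M^*$.
\end{definition}

Regular elements exist, by Zariski density. If $\gamma$ is regular, then $r(\gamma)$ has the four distinct eigenvalues $\pm a^{\pm 1/2}$, and the eigenvalues of $\gamma$ on $W$ are $a, a^{-1}, 1, -1$. So $W^{\gamma}$ is the line spanned by
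\[ w_\gamma = r(\gamma) - r(\gamma)^{-1}, \]
and $c$ vanishes at $\gamma$ if and only if $\langle w_\gamma, c(\gamma)\rangle = 0$.

The $\QQ_p$-algebra generated by $G_\QQ$ in $\End(M^*)$ is central simple of degree $4$ over the trace field $E_0$. It contains an idempotent of rank one, so it is $\End_{E_0}(M_0)$ for a model $M_0$ of $M^*$ over $E_0$.

\begin{lemma}\label{lem:cheb}
If $z_1, \dots, z_d, c \in H^1(\QQ, M_0)$ are linearly independent over $E_0$, where $d \ge 0$, then there is a regular element at which all the $z_i$ vanish and $c$ does not.
\end{lemma}

\begin{proof}
A central element of $r(G_\QQ)$ acts on $M_0$ by a scalar other than $1$, so the classes remain independent on $\ker r$. They define a $G_\QQ$-equivariant homomorphism $\ker r \to M_0^{d+1}$. The $\QQ_p$-span of its image is an $\End_{E_0}(M_0)$-module, so it is everything, and the image is open. If $\gamma_0$ is regular then so is $\gamma_0^{p^j}$, and the values of our classes at $\gamma_0^{p^j}$ tend to $0$ in the line $M_0/(\gamma_0 - 1)$. We can therefore take $g\gamma_0^{p^j}$, with $j$ large and a suitable $g \in \ker r$.
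\end{proof}

\section{Asai--Flach classes}

\subsection{The two regulators}

Let $\sd$ be the function $\log(y^6|\Delta(\tau)|)$ on the modular curve of level one. Let $\cI$ be the span of its $H(\AA_f)$-translates, modulo locally constant functions. Taking leading terms at the cusps identifies $\cI$ with $\bigotimes_\ell I_\ell$, where $I_\ell$ is the normalised induction of $|\cdot|^{1/2}\boxtimes|\cdot|^{-1/2}$. Recall that $I_\ell$ is generated by its spherical vector, and is an extension of the trivial representation by the Steinberg representation $\mathrm{St}_\ell$.

Let $\cU \subset \cI$ be the hyperplane spanned by the differences of two translates of $\sd$. Each difference is $\log|u|$, for $u$ a quotient of two translates of $\Delta$. We identify $\cU$ with the span of these modular units modulo constants.

The $\pi$-part of the cohomology of $Y(U)_{\QQbar}$ lies in degree $2$, and is $\pi_f^U \otimes M$ \cite[\S4.4]{LLZ}. So a vector $x \in \pi_f^U$ sends the \'etale realisation of $\iota_*(u) \in H^3_{\mot}(Y(U), \QQ(2))$ to a class in $H^1(\QQ, M^*)$. We multiply this class by the volume of $U \cap H(\AA_f)$, to make it independent of $U$, and call the result $z(x,u)$. Constants $u$ give zero, since $W$ has no invariants over any number field. We also put
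\[ \reg(x,u) = \int_{[\PGL_2]} \eta_x \log|u|, \]
where $\eta_x \in \pi$ has finite part $x$ and weight $(2,-2)$. Both $z$ and $\reg$ are $H(\AA_f)$-invariant pairings on $\pi_f \times \cU$.

\begin{definition}
We let $\cZ \subset H^1(\QQ, M^*)$ be the span of the classes $z(x,u)$.
\end{definition}

\begin{lemma}\label{lem:allmaps}
Any Galois-equivariant map from the cuspidal part of $H^2_{\et}(Y(U)_{\QQbar}, \QQ_p(2))$ to $M^*$ sends the classes $\iota_*(u)$, for $u \in \cU$, into $\cZ$. The same holds for $Y^*(U)$. In particular, $\cZ$ is defined over $E_0$.
\end{lemma}

\begin{proof}
Such a map factors through the eigenspaces of those $\pi_1$ whose Asai representation is $M$. Comparing the Lie algebras of the images, we see that $\pi_1$ is a twist of $\pi$ or $\pi^\sigma$ by a character $\mu$. As $M$ has no self-twists, $\mu$ is trivial on $\AA^\times$. Now $\mu\circ\det$ is a locally constant function on the tower, defined over $\QQ$ and equal to $1$ on the image of $\iota$; and the involution $\sigma$ fixes that image. So $\pi_1$ gives the same classes as $\pi$. At suitably deep levels $Y^*$ is open and closed in $Y$, which gives the second statement.
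\end{proof}

\subsection{Multiplicity one}

By (H1) there are infinitely many split primes $\ell = \fl\bar\fl$, prime to $\fN$, with $a_\fl^2 \ne a_{\bar\fl}^2$. We call them \emph{separating}. For such $\ell$, the representations $\pi_\fl$ and $\pi_{\bar\fl}$ are not twists of one another, so $\pi_\ell$ has no $\SL_2(\QQ_\ell)$-coinvariants. We need a uniform version of this fact; compare \cite{Fla}. Let $P_\ell(X)$ be the operator-valued Asai Euler factor of \cite[\S2.7]{LLZ}.

\begin{lemma}\label{lem:flach}
Let $\ell$ be separating. There are finitely many $c_i \in E$, $h_i \in \SL_2(\QQ_\ell)$ and $g_i \in G^*(\QQ_\ell)$ with the following property: if $f$ is a spherical vector in a representation of $G^*(\QQ_\ell)$ with trivial central character, and $P_\ell(X)$ acts on $f$ as it does on $\cF$, then $f = \sum c_i(h_i - 1)g_i f$.
\end{lemma}

\begin{proof}
Let $T_1, T_2$ be the Hecke operators of $t = \operatorname{diag}(\ell, \ell^{-1})$ in the two factors of $\SL_2(\QQ_\ell)^2$. All the cosets occurring in $T_1$ or $T_2$ lie in the orbit of $(t,1)$ under the diagonal $\SL_2(\QQ_\ell)$, and the two operators have the same degree. So $T_1 - T_2$ acts on spherical vectors as a sum of terms $(h-1)g$. Finally, $(T_1 - T_2)^2$ acts on $f$ as $(a_\fl^2 - a_{\bar\fl}^2)^2 \ne 0$.
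\end{proof}

\begin{proposition}\label{prop:multone} \
\begin{enumerate}[(i)]
\item There are $x \in \pi_f$ and $h_0 \in \SL_2(\AA_f)$ such that $\int \eta_x \cdot(h_0\sd - \sd) \ne 0$.
\item There is a class $z_0$ such that $z(x,u) = \reg(x,u)\, z_0$ for all $x$ and $u$. In particular $\dim\cZ \le 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The forms $\eta_x$ are orthogonal to locally constant functions. So their integrals against Eisenstein series of weight $0$ are holomorphic at the pole of the latter, and define an invariant pairing on $\pi_f \times \cI$. By Kronecker's limit formula this is a multiple of $\int\eta_x\sd$ on the spherical vector. The pairing unfolds to an Euler product (cf.~\cite[\S5.3]{LLZ}). The unramified factors give the Asai $L$-function at the right-hand edge of the critical strip, which is non-zero \cite{Sha}. The archimedean factor is a Gamma integral. The remaining factors converge, and can be made non-zero by choosing vectors of small support in the Kirillov model. As $\sd$ generates $\cI$, we have $\int\eta_x\sd \ne 0$ for some $x$. This linear form in $x$ cannot be $\SL_2(\AA_f)$-invariant, which gives (i).

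(ii) Take a separating prime $\ell$, and put $\cU' = \mathrm{St}_\ell \otimes \bigotimes_{\ell' \ne \ell} I_{\ell'} \subset \cU$. Since $\SL_2(\QQ_\ell)$ acts trivially on $\cU/\cU'$, an invariant pairing on $\pi_f \times \cU$ is determined by its restriction to $\pi_f \times \cU'$. The local spaces of invariant pairings have dimension at most $1$, by \cite{Pra} for $\mathrm{St}_\ell$, and by \cite{HS, Loe} for the reducible representations $I_{\ell'}$. So every invariant pairing is a multiple of $\reg$.
\end{proof}

\subsection{Reduction at inert primes}\label{sect:inert}

From here until the end of \S\ref{sect:deform}, we fix \emph{a regular element $\gamma$ at which $\cZ$ vanishes}.

Choose distinct primes $q = q_n$, with Frobenius elements $\Frob_q$ tending to $\gamma$, such that $r$ and a cocycle spanning $\cZ$ take the same values modulo $p^n$ at $\Frob_q$ and at $\gamma$. We always take $n$ large. Then $q$ is inert in $F$, we have $q \equiv 1 \bmod p^n$, and the class of $q$ modulo any fixed integer is independent of $n$. Fix surjections $\log: \FF_{q^2}^\times \to \ZZ/p^n$.

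\begin{definition}
An element of an $\cO_n$-module, depending on $n$, is \emph{negligible} if it is killed by a power of $p$ independent of $n$. The word \emph{fixed} will mean ``independent of $n$''.
\end{definition}

For a supersingular elliptic curve $x$ over $\overline\FF_q$, put
\[ \se(x) = \log\left((\Delta^{q+1}/E_{q+1}^{12})(x)\right). \]
On supersingular curves $E_{q+1}$ does not vanish, and an isogeny of degree prime to $q$ multiplies it by the degree \cite{Rob80}. So the difference of two translates of $\se$ is $(q+1)\log u$ plus a constant, for some unit $u \in \cU$.

Let $B$ be the quaternion algebra ramified at $q$ and $\infty$, with any identification $B \otimes \AA_f^q = M_2(\AA_f^q)$. Let $G'$ be the group of elements of $(B\otimes F)^\times$ with rational norm. Fix a sufficiently small $U \subset G^*(\AA_f)$, and a finite set of primes $S$ outside which $U$ is the standard maximal compact subgroup. The set of supersingular points of $Y_\QQ(U \cap H)$ over $\overline\FF_q$ is
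\[ \Sigma(U) = B^\times\backslash B^\times(\AA_f)/(U^q \cap H)\cO_{B,q}^\times. \]

Exactly two maximal orders of $B \otimes F_q$ contain $\cO_{B,q}$. Let $U_q' \subset G'(\QQ_q)$ be the subgroup defined by either of them. We use the following description of the supersingular locus \cite{BG, KR, Liu}. The divisor of the corresponding partial Hasse invariant on $Y^*(U)_{\overline\FF_q}$ is a disjoint union of projective lines. These are indexed, Hecke-equivariantly, by
\begin{equation}\label{eq:components}
G'(\QQ)\backslash G'(\AA_f)/U^qU_q',
\end{equation}
and the natural map from $\Sigma(U)$ to this set sends $x$ to the line through $\iota(x)$. The modular curve meets these lines transversally, since the partial Hasse invariant restricts to the Hasse invariant.

By an \emph{$\cF$-form of level $U$} we mean an $\cO$-valued function on \eqref{eq:components}, invariant under the centre, on which $P_\ell(X)$ acts as it does on $\cF$ for all $\ell \notin S \cup \{q\}$.

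\begin{proposition}\label{prop:ss}
Fix $g \in H(\QQ_S)$ such that $U \cap H \subset gH(\widehat\ZZ)g^{-1}$. For each $n$, let $f$ be an $\cF$-form of level $U$. Then $\sum_{x \in \Sigma(U)} f(x) = 0$, and $\sum_{x \in \Sigma(U)} f(x)\se(xg)$ is negligible.
\end{proposition}

\begin{proof}
The first statement follows from Lemma \ref{lem:flach}. The same lemma expresses the second sum, up to a fixed denominator, in terms of translates of $f$ and differences of translates of $\se$. After shrinking $U$ and enlarging $S$ by a fixed amount, it therefore suffices to treat $\sum f(x)\log u(x)$ for a fixed unit $u \in \cU$.

The Frobenius of $\FF_{q^2}$ acts on the supersingular points and lines through the centre. So they are all defined over an extension $k/\FF_{q^2}$ of fixed degree. For each line $C$ we have $H^3_{\et}(C_k, \cO_n(2)) = k^\times \otimes \cO_n$, and the class of $\iota_*(u)$ restricts to the product of the $u(x)$ over the $x$ with $\iota(x) \in C$. Up to a fixed factor, our sum is therefore the pairing of $\iota_*(u)$ with the cycle $Z_f = \sum f(C)\, C$.

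Choose a fixed polynomial $T$ in the central Hecke operators and the coefficients of the $P_\ell(X)$, which is non-zero on $\cF$, kills $H^3_{\et}(Y^*(U)_{\QQbar}, \cO)$, and maps $H^2_{\et}(Y^*(U)_{\QQbar}, \cO(2))$ into a lattice in a sum of copies of $M^*$. The Hochschild--Serre spectral sequence attaches to $T^2\iota_*(u)$ a fixed cocycle $z$ with values in this lattice. Its components lie in $\cZ$, by Lemma \ref{lem:allmaps}. The pairing of $T^2\iota_*(u)$ with $Z_f$ is a fixed non-zero multiple of our sum, and by smooth base change it equals $\langle z(\Frob_k), [Z_f]\rangle$.

By the choice of $\gamma$ and $q$, a fixed multiple of $z(\Frob_q)$ lies in the image of $\Frob_q - 1$ modulo $p^n$. The same multiple of $z(\Frob_k)$ then lies in the image of $\Frob_k - 1$. As $[Z_f]$ is invariant under $\Frob_k$, the result follows.
\end{proof}

\section{Siegel modular forms of weight two}

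\subsection{Coherent cohomology}

For a neat level $K \subset \GSp_4(\AA_f)$, let $X(K)$ be a toroidal compactification of the Siegel threefold, with boundary $\partial$ and Hodge line bundle $\omega$. We take it over $\cO$ if $K$ is prime to $p$. Put
\[ \cS = \omega^2(-\partial), \qquad H^i(K, A) = H^i(X(K), \cS \otimes A). \]
These groups are independent of the compactification, and have pullback maps, trace maps and Hecke operators \cite[\S3]{BCGP}. The higher direct images of $\omega^k(-\partial)$ on the minimal compactification vanish \cite{Lan}.

Let $E_4$ and $E_6$ be the Siegel Eisenstein series of level one. They have integer Fourier coefficients, and restrict to the elliptic Eisenstein series on the boundary. Let $X_4$, $X_6$ and $X_{46}$ be the open sets where $E_4$, $E_6$ and $E_4E_6$ are invertible. They are preimages of affine subsets of the minimal compactification, so $\cS$ and $\cS/p^n$ have no higher cohomology on them.

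\subsection{Yoshida lifts}

Let $\lambda$ be the system of spherical Hecke eigenvalues for $\GSp_4$ corresponding to $r$. Let $(V, Q)$ be a positive definite quaternary quadratic space, $f$ an automorphic form on $\SO(V)$ of trivial weight, and $\varphi$ a Schwartz function on $V(\AA_f)^2$. We put
\[ \Theta(f,\varphi)(Z) = \int_{[\SO(V)]} f(h)\sum_{x \in V^2}\varphi(h^{-1}x)\, e(\tr Q(x)Z)\, dh, \]
where $Q(x)$ is the Gram matrix with diagonal entries $Q(x_1), Q(x_2)$.

\begin{proposition}\label{prop:yoshida} \
\begin{enumerate}[(i)]
\item The generalised $\lambda$-eigenspaces in $\varinjlim H^0(K, \CC)$ and $\varinjlim H^1(K, \CC)$ are isomorphic. Each is a finite direct sum of distinct irreducible representations $\Pi$ of $\GSp_4(\AA_f)$, whose local factors lie in the tempered $L$-packets attached to $\Ind\pi$. In particular, $\Pi_p$ is unramified and is the same for all $\Pi$.
\item On each connected component, a form in the $\lambda$-eigenspace of $H^0$ is a finite sum of series $\Theta(f,\varphi)$, where $V$ has discriminant $D$ and $f$ comes from a Jacquet--Langlands transfer of $\pi$ or $\pi^\sigma$.
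\end{enumerate}
\end{proposition}

\begin{proof}
These facts are known (cf.~\cite[\S2]{HP}), and we only recall the sources. By Serre duality and \cite{Su}, the eigenspaces are computed by automorphic forms. Only cusp forms contribute, since the automorphic induction of $\pi$ to $\GL_4$ is cuspidal. By \cite{GT}, the cuspidal representations with eigenvalues $\lambda$ form one stable tempered packet, and each has multiplicity one. The archimedean packet consists of a holomorphic and a generic limit of discrete series, contributing one dimension to $H^0$ and to $H^1$ respectively. This gives (i). Roberts \cite{Rob01} constructs every member of this packet as a theta lift from a quaternary space of discriminant $D$, which is definite for the holomorphic members. This gives (ii).
\end{proof}

\subsection{Fourier--Jacobi functionals}\label{sect:FJ}

We work on the identity component at the principal level $K(N)$, and write $Z = \stbt{\tau}{z}{z}{\tau'}$. We embed $\SL_2$ in $\Sp_4$ through the variable $\tau$. Choose $m \in \QQ_{>0}$, $t \in \QQ$, and a Schwartz function $\psi$ on $\AA_f$. For a form $\Phi$ of weight $2$, the coefficient of $e(m\tau')$ has a theta decomposition \cite[\S5]{EZ}
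\[ \sum_{t' \in \QQ} \Phi_{m,t'}(\tau)\, e(mt'^2\tau + 2mt'z). \]
Here $\Phi_{m,t'}$ is periodic in $t'$, and these functions form a vector-valued form of weight $3/2$. We define
\[ J[\Phi](\tau) = \Phi_{m,t}(\tau)\cdot\sum_{s \in \QQ}\psi(s)\, e(Dms^2\tau). \]
This has weight $2$ for $\Gamma(N')$, where the multiple $N'$ of $N$ depends only on $(N,m,t,\psi)$. For $g \in \SL_2(\ZZ)$, the form $J[\Phi]|g$ is a finite linear combination of expressions of the same kind in $\Phi|g$, with coefficients depending only on $g \bmod N'$.

The definition applies to quotients of cusp forms by modular forms. So $J$ is a $\CC$-linear map of sheaves on the minimal compactification, from the direct image of $\cS$ to that of $\Omega^1_{X(N')}$. Composing the induced map on $H^1$ with the trace map of the modular curve $X(N')$ gives a linear form
\[ \Lambda = \Lambda_{m,t,\psi}: H^1(K(N), \CC) \to \CC. \]
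We divide by the degree of $X(N')$ over the $j$-line, so that $\Lambda$ is independent of the level.

Concretely, the restriction of a class to $X_4 \cup X_6$ is represented by some $\Phi \in H^0(X_{46}, \cS)$. Then $\Lambda$ is a non-zero constant times the sum of the residues of $J[\Phi]\,d\tau$ at the zeros of $E_4(\tau)$.

\section{The complex regulator}\label{sect:complex}

\subsection{Statement}

\begin{theorem}\label{thm:detect}
There is a representation $\Pi$ as in Proposition \ref{prop:yoshida} with the following property: for every $N \ge 3$, the linear forms $\Lambda_{m,t,\psi}\circ k$, with $k \in \GSp_4(\widehat\ZZ)$, have no common non-trivial zero on $\Pi^{K(N)} \subset H^1(K(N), \CC)$.
\end{theorem}

Every element of $\GSp_4(\AA_f)$ can be written as $bk$, with $k \in \GSp_4(\widehat\ZZ)$ and $b$ a rational element of the Borel subgroup with positive similitude. Such a $b$ acts by $Z \mapsto \nu\,{}^t\!gZg + Z_0$, with $g$ triangular. It multiplies both $\tau$ and the index $m$ by elements of $\nu\QQ^{\times 2}$, so $\Lambda\circ b$ is a multiple of another form $\Lambda_{m',t',\psi'}$. Hence the common kernel of all the $\Lambda\circ k$ is a subrepresentation.

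By multiplicity one, it therefore suffices to find one class in the $\lambda$-eigenspace on which some $\Lambda$ is non-zero. This occupies the rest of the section.

\subsection{A theta lift to $H^1$}

In this section, let $V = \QQ\sqrt D \oplus \mathfrak{sl}_2(\QQ) \subset M_2(F)$, with $Q = \det$. It has signature $(2,2)$, and $G^*/\mathbf{G}_m = \SO(V)$ via $x \mapsto gx(g^\sigma)^{-1}$. The vector $v_0 = \sqrt D$ has $Q(v_0) = D$ and stabiliser $\PGL_2$.

For $x \in V \otimes \RR$, let $x^+ \in \CC$ be its projection to the positive plane spanned by $v_0$ and $\stbt0{-1}10$, and put $R(x) = |x^+|^2 - Q(x) \ge 0$. Let $\eta \in \pi$ be a form of weight $(2,-2)$. We choose the complex coordinate so that $\eta(h)\,((h_\infty^{-1}x)^+)^2$ is right invariant under $\SO(2) \times \SO(2)$. With $Y = \operatorname{Im} Z$, define
\[ \Xi = \det Y \int_{[\SO(V)]} \eta(h) \sum_{x \in V^2} \varphi(h^{-1}x)\, e(\tr Q(x)Z)\, e^{-4\pi\tr R(x)Y}\; {}^t w\, d\bar Z\, w \; dh, \qquad w = Y^{-1}\begin{pmatrix} x_2^+ \\ -x_1^+\end{pmatrix}. \]
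Here and below, $R$ and $x \mapsto x^+$ are evaluated at $h_\infty^{-1}x$.

The polynomials $x_i^+x_j^+$ are harmonic, so the transformation law of theta series shows that $\Xi$ is a $(0,1)$-form with values in $\omega^2$. Its coefficients are restrictions to $\Sp_4$ of vectors in the theta lift of $\pi$. This lift is cuspidal, and lies in the packet of Proposition \ref{prop:yoshida} \cite{Rob01}. In particular it has the infinitesimal character attached to $\omega^2$. So $\Xi$ is harmonic and rapidly decreasing, and defines a class in the $\lambda$-eigenspace of $H^1$, restricted to the identity component \cite{Har}.

We take $m = D$ and $\varphi = \varphi_1(x_1)\varphi_2(x_2)$, where $\varphi_2$ is the characteristic function of a sufficiently small neighbourhood of $v_0$. Put
\[ y = \operatorname{Im}\tau, \qquad \zeta = \operatorname{Im} z/y, \qquad y' = \det Y/y, \qquad x' = x_1 + \zeta x_2. \]
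Then
\begin{equation}\label{eq:w}
\tr R(x)Y = yR(x') + y'R(x_2), \qquad {}^t w = \left(\frac{x_2^+}{y} + \frac{\zeta x'^+}{y'},\ -\frac{x'^+}{y'}\right).
\end{equation}
Write the $m$-th Fourier component of $\Xi$ in $\operatorname{Re}\tau'$ as $(A_1\,d\bar\tau + A_2\,d\bar z + A_3\,d\bar\tau')\,e(m\tau')$.

\begin{lemma}\label{lem:limit}
As $y' \to \infty$, locally uniformly in $(\tau,z)$, we have $A_2 = O(1/y')$ and $A_3 = O(1/y'^2)$, and $A_1$ tends to
\[ A(\tau,z) = \frac{C}{y}\int_{[\PGL_2]} \eta(h)\sum_{x_1 \in V}\varphi_1(h^{-1}x_1)\, e\big(Q(x_1)\tau + (x_1,v_0)z\big)\, e^{-4\pi yR(x_1)}\, dh \]
for a constant $C \ne 0$.
\end{lemma}

\begin{proof}
By Witt's theorem, the sum over $x_2$ unfolds the integral to $\PGL_2(\QQ)\backslash\SO(V)(\AA)$. The sum over $x_1$ is a Gaussian sum over a translate of a lattice, and so is dominated by an untranslated one, which has moderate growth on $[\SO(V)]$. Its product with the cusp form $\eta$ is therefore bounded.

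The space $\PGL_2(\RR)\backslash\SO(V)(\RR)$ is the quadric $Q(x_2) = D$. Its invariant measure is $dR$ times the measure on two circles, where $R = R(x_2)$. The measures $y'(D+R)e^{-4\pi y'R}\,dR$ have bounded mass, and converge to a positive multiple of the Dirac measure at $R = 0$. The lemma now follows from \eqref{eq:w}.
\end{proof}

\subsection{Evaluation of $\Lambda$}

\begin{lemma}\label{lem:stokes}
Up to a non-zero constant, $\Lambda(\Xi)$ is the limit of the integrals of $J[A]\,d\tau\wedge d\bar\tau$ over truncated fundamental domains for $\Gamma(N')$.
\end{lemma}

\begin{proof}
The rapidly decreasing Dolbeault complex resolves $\cS$ \cite{Har}. So $\Xi = \bar\partial u_i$ on $X_i$, for $i = 4, 6$, with $u_i$ rapidly decreasing at the boundary and $u_4 - u_6 = \Phi$ a \v{C}ech representative.

Consider the coefficient of $e(m\tau')$ in $u_i$, which is defined for large $y'$ wherever $E_i(\tau) \ne 0$. Its derivatives in $\bar\tau$, $\bar z$, $\bar\tau'$ are $A_1$, $A_2$, $A_3$. By Lemma \ref{lem:limit} it has a locally uniform limit as $y' \to \infty$. This limit is holomorphic in $z$, transforms as a Jacobi form, and has $\bar\tau$-derivative $A$. Applying $J$ to it gives a function $J[u_i]$ of weight $2$ with $\bar\tau$-derivative $J[A]$.

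We have $J[u_4] - J[u_6] = J[\Phi]$, and $J[u_6]$ is continuous at the zeros of $E_4$. So the lemma follows from Stokes' theorem for $J[u_4]\,d\tau$, once we know that the constant term of $J[u_4]$ tends to $0$ at each cusp. Translation by $\SL_2(\ZZ)$ only changes $\varphi_1$, $t$ and $\psi$, so it suffices to treat the cusp $\infty$ for general $t$.

Write $u_4 = \sum_T u_T(Y)\,e(\tr TZ)$, and take $\zeta = -t$. The constant term is the limit as $y' \to \infty$ of $\sum_s\psi(s)u_{T_s}(Y)$, where $T_s$ is the matrix with $\tr T_sY = -Dms^2y + my'$ and off-diagonal entry $mt$. For fixed large $y'$, the function $u_{T_s}$ tends to $0$ as $y \to \infty$, because $u_4$ does. By \eqref{eq:w}, its derivative in $y$ is a constant times
\[ \frac{y'}{y}\int_{[\SO(V)]}\eta(h)\sum_{Q(x) = T_s}\varphi(h^{-1}x)\,(x_2^+)^2\, e^{-4\pi yR(x') - 4\pi y'R(x_2)}\, dh. \]
For $s = 0$ this vanishes, since $T_0$ is singular and $\Xi$ is cuspidal. For $s \ne 0$ in the support of $\psi$, the number $Q(x') = -Dms^2$ is negative and bounded away from $0$. So $R(x')$ is bounded away from $0$, and is at least half the majorant $Q(x') + 2R(x')$. The estimates of Lemma \ref{lem:limit} then bound the sum of these derivatives by $O(e^{-cy})$ for some $c > 0$, uniformly in $y' \ge 1$. Integrating from $y$ to $\infty$ proves the claim.
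\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}]
Take $t = 0$. The map $(x_1, s) \mapsto x_1 + Ds$ identifies $v_0^\perp \oplus \langle Dm\rangle$ with $(M_2(\QQ), \det)$, and
\[ y^2J[A] = C\int_{[\PGL_2]}\eta(h)\,\vartheta(\tau,h;\varphi')\,dh, \qquad \vartheta(\tau,h;\varphi') = y\sum_{x \in M_2(\QQ)}\varphi'(h^{-1}xh)\, e(\tau\det x)\, e^{-4\pi yR(x)}, \]
where $\varphi' = \varphi_1|_{v_0^\perp} \otimes \psi$. Such products span all Schwartz functions on $M_2(\AA_f)$.

Let $\eta$ and $h_0$ be as in Proposition \ref{prop:multone}(i), and let $\varphi'$ be the difference of the characteristic functions of $h_0M_2(\widehat\ZZ)$ and $M_2(\widehat\ZZ)$. Then $\varphi'(0) = 0$, so $\vartheta$ is absolutely integrable in $\tau$. The regularised integral of the Siegel theta function of the even unimodular lattice of signature $(2,2)$, at the point $(\tau_1,\tau_2)$, is a non-zero multiple of $\sd(\tau_1) + \sd(\tau_2)$ plus a constant; this is \cite[Theorem 13.3]{Bor} for the constant function $1$. So the integral of $\vartheta$ is a non-zero multiple of $h_0\sd - \sd$.

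By Lemma \ref{lem:stokes}, the non-zero number $\int\eta\cdot(h_0\sd - \sd)$ is therefore a finite linear combination of values $\Lambda(\Xi)$. One of these is non-zero.
\end{proof}

\section{Derived Hecke operators}\label{sect:derived}

\subsection{Statement}

Fix $\Pi$ as in Theorem \ref{thm:detect}, a level $K = K(N)$ with $N \ge 3$ prime to $p$ and divisible by $D\Nm(\fN)$, and a non-zero form $\theta \in \Pi^K \cap H^0(K,\cO)$.

Let $K_0 \subset K_{\mathrm{Si}} \subset K$ be the Iwahori and Siegel parahoric levels at $q = q_n$. Let $T$ be the diagonal torus, $\Gamma_q = T(\FF_q) \otimes \ZZ/p^n$, and $K_1$ the kernel of $K_0 \to \Gamma_q$. For compatible cone decompositions, $X(K_1) \to X(K_0)$ is \'etale with group $\Gamma_q$: the inertia groups at the boundary are unipotent, and $p \ne q$.

Let $\mathcal X$ be the group of characters of $T$ trivial on the centre, tensored with $\cO$. Each $\chi \in \mathcal X$ gives a homomorphism $\log\chi: \Gamma_q \to \cO_n$, and hence a class $\fS_\chi$ in the $H^1$ of the structure sheaf of $X(K_0)$ modulo $p^n$. For $x \in H^0(K_0,\cO_n)$, the class $x \cup \fS_\chi$ is the obstruction to finding $x' \in H^0(K_1,\cO_n)$ with
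\[ (a - 1)x' = \log\chi(a)\cdot x \qquad (a \in \Gamma_q). \]

Let $\mu$ be the minuscule cocharacter for which the translate $\mu(q)\theta$ has level $K_{\mathrm{Si}}$. Let $\chi_\mu \in \mathcal X$ be the character of the Siegel Levi subgroup with $\langle\chi_\mu,\mu\rangle = 1$; on $\Sp_4$ it is the determinant or its inverse. We define $\chi_{\mu'}$ similarly for the four Weyl conjugates $\mu'$ of $\mu$. The class $\fS_{\chi_\mu}$ is defined at level $K_{\mathrm{Si}}$, and following \cite{HV} we put
\[ \cD\theta = \Tr^{K_{\mathrm{Si}}}_K\left(\mu(q)\theta \cup \fS_{\chi_\mu}\right) \in H^1(K,\cO_n). \]

\begin{theorem}\label{thm:derived}
The class $\cD\theta$ is negligible.
\end{theorem}

In the rest of this section we extend scalars to the completed maximal unramified extension of $\cO$.

\subsection{The Shimura class}

For supersingular elliptic curves $x, x'$ in characteristic $q$, let $\Theta(x,x')$ be the theta series of the degree form on $\operatorname{Hom}(x,x')$. It has weight $2$ and level $\Gamma_0(q)$. Let $\fS$ be the class of the $\ZZ/p^n$-subcover of $X_1(q) \to X_0(q)$; it pairs with cusp forms of weight $2$ by Serre duality. The following lemma is due to \cite{DHRV}, and we include a proof in the form we need.

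\begin{lemma}\label{lem:DHRV}
There is a $b \in \ZZ/p^n$ such that, whenever $\sum n_{x,x'} = 0$,
\[ \Big\langle \sum n_{x,x'}\Theta(x,x'),\ \fS\Big\rangle = b\sum n_{x,x'}\left(\se(x) + \se(x')\right). \]
\end{lemma}

\begin{proof}
Let $I$ be the Eisenstein ideal, and $\mathcal M$ the $\ZZ_p$-module of supersingular divisors of degree zero. Then $I$ kills $\fS$, and $\mathcal M/I\mathcal M$ is cyclic \cite{Maz, Eme}. The product of $\Delta$ over the $\ell + 1$ quotients of degree $\ell$ is $\pm\ell^{12}\Delta^{\ell+1}$. Hence $(T_\ell - \ell - 1)\se$ is the constant $-12(\ell-1)\log\ell$, which is a unit for some $\ell$; and $\se$ is invariant under Frobenius. It follows that a $\ZZ/p^n$-valued function killed by $I$ modulo constants has the form $b\se + b'$, and that a function killed by $I$ is constant.

Put $s(x,x') = \langle\Theta(x,x') - \Theta(x_0,x_0), \fS\rangle$. This is symmetric, and $\Theta$ is Hecke-equivariant in each variable. So $s(x,\cdot) - s(x_0,\cdot)$ is killed by $I$, and is constant. Thus $s(x,x') = s(x,x_0) + s(x',x_0)$. Finally, $s(\cdot,x_0)$ is killed by $I$ modulo constants.
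\end{proof}

\subsection{Passage to the modular curve}

Fix a linear form $\Lambda$, and put $\bar J[\Phi] = \sum_g J[\Phi]|g$, where $g$ runs over representatives of $\Gamma(N')\backslash\SL_2(\ZZ)$ congruent to $1$ modulo $q$. After multiplying $\psi$ by a fixed power of $p$, the map $\bar J$ preserves integrality of Fourier coefficients, by \S\ref{sect:FJ}.

For $\Phi \in H^0(X_{46},\cS)$, the form $\bar J[\Phi]$ is then an integral differential on the $j$-line with poles at $0$ and $1728$. These two sections are disjoint, as $p \ge 5$. We rescale $\Lambda$ to be the residue at $j = 0$. The same formula defines $\Lambda$ on $H^1(K,\cO_n)$.

The cosets of $K_{\mathrm{Si}}$ in $K$ correspond to Lagrangian planes in $\FF_q^4$. The Jacobi group has two orbits on these, of sizes $q+1$ and $q^2(q+1)$. So for $\Psi$ of level $K_{\mathrm{Si}}$ we have
\[ \Tr\Psi = \sum_{g \in \Gamma_0(q)\backslash\SL_2(\ZZ)}(\Psi + \Psi^\flat)|g, \qquad \Psi^\flat = \sum_{a,b \bmod q}\Psi|w_2u_{a,b}. \]
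Here $w_2$ is congruent modulo $q$ to the Weyl element in the variable $\tau'$, the element $u_{a,b}$ acts by
\[ (\tau,z,\tau') \mapsto (\tau,\ z + a\tau,\ \tau' + 2az + a^2\tau + b), \]
and all representatives are chosen congruent to $1$ modulo $N'$.

\begin{lemma}\label{lem:tocurve}
Let $\Phi$ be the restriction of $\mu(q)\theta$ to the identity component. Then $\Lambda(\cD\theta) = \pm\langle\bar J[\Phi + \Phi^\flat], \fS\rangle$.
\end{lemma}

\begin{proof}
Over $X_i$, for $i = 4,6$, choose a section $\Phi_i$ modulo $p^n$ on the cyclic cover defined by $\chi_\mu$, with $(a-1)\Phi_i = \log(a)\Phi$. Then $\cD\theta$ is represented by $\Tr(\Phi_4 - \Phi_6)$.

The operation $\Psi \mapsto \bar J[\Psi + \Psi^\flat]$ is also defined on this cover. It takes values in forms on the Shimura cover of $X_0(q)$, and is equivariant for the covering groups. So it sends $\Phi_4 - \Phi_6$ to a \v{C}ech representative of $\pm\bar J[\Phi + \Phi^\flat] \cup \fS$. The remaining sum over $g$ is the trace from $X_0(q)$ to the $j$-line.
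\end{proof}

\subsection{An identity of theta series}

\begin{proposition}\label{prop:seesaw}
We have $\bar J[\Phi] = 0$. There are a fixed level $U$, and fixed elements $g_i, g_i' \in H(\QQ_S)$, finite in number, such that a fixed non-zero multiple of $\bar J[\Phi^\flat]$ is equal to
\[ \sum_i\sum_{x \in \Sigma(U)} f_i(x)\,\Theta(xg_i, xg_i') \]
for some $\cF$-forms $f_i$ of level $U$.
\end{proposition}

\begin{proof}
Up to a power of $q$, we have $\Phi(Z) = \theta_1(qZ)$, where $\theta_1$ is a translate of $\theta$ depending only on $q \bmod N$. By Proposition \ref{prop:yoshida}(ii), we may replace $\theta_1$ by a fixed series $\Theta(f,\varphi)$. Let $S$ be a finite set containing the primes dividing $2pDN'$, outside which $f$, $\varphi$ and $\psi$ are unramified, $m$ is a unit and $t$ is integral. As $q \notin S$, the function $\Phi$ has no Fourier--Jacobi coefficient of index $m$. This proves the first statement.

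From now on we give $V$ the quadratic form $Q' = qQ$. Then $\Phi$ is the theta series of $(V,Q')$ attached to $f$ and $\varphi$. Let $\mathcal L \subset V_q$ be the lattice defining $\varphi_q$; its dual for $Q'$ is $q^{-1}\mathcal L$. By the formulae for the Weil representation, $\Phi^\flat$ is $\pm q^{-1}$ times the theta series in which $\varphi_q$ is replaced by
\[ \varphi_q^\flat(x_1,x_2) = \mathbf 1\left[x_2 \in q^{-1}\mathcal L,\ Q'(x_2) \in \ZZ_q\right]\cdot\sum_{a \bmod q}\mathbf 1_{\mathcal L}(x_1 + ax_2). \]
We write $\varphi^\flat$ for the resulting Schwartz function.

We may suppose that there is a $v_0 \in V$ with $Q'(v_0) = m$, since otherwise $J[\Phi^\flat] = 0$. The space $v_0^\perp \oplus \langle Dm\rangle$ has square discriminant, so it is $(B, Dm\cdot\Nrd)$ for a definite quaternion algebra $B$. The stabiliser of $v_0$ is $B^\times/\QQ^\times$, and the even Clifford algebra of $V$ is $B \otimes F$. Unfolding the sum over $x_2$ writes $J[\Phi^\flat]$ as a finite linear combination of terms
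\begin{equation}\label{eq:unfold}
\int_{[B^\times/\QQ^\times]} f(hk)\sum_{b \in B}\varphi_k(h^{-1}bh)\, e(Dm\Nrd(b)\tau)\, dh,
\end{equation}
with $k \in \SO(V)(\AA_f)$ and $\varphi_k(x + s) = \varphi^\flat(k^{-1}(x + tv_0), k^{-1}v_0)\,\psi(s)$ for $x \in v_0^\perp$. We describe the double cosets $k$ which contribute, prime by prime.

\emph{Outside $S \cup \{q\}$}, there is one double coset, $B$ is split, and $\varphi_k$ is the characteristic function of a maximal order.

\emph{At $q$}, we need $v_0 \in q^{-1}k\mathcal L$. The lattice $\mathcal L' = k\mathcal L + \ZZ_qv_0$ is then integral, and splits as $\ZZ_qv_0 \oplus \mathcal L''$; and $\varphi_k$ is the characteristic function of $\mathcal L'' \oplus \ZZ_q$. The discriminant form of $\mathcal L'$ is the orthogonal complement of an isotropic line in $q^{-1}k\mathcal L/k\mathcal L$, modulo that line. Because $q$ is inert, this is an anisotropic plane. Hence $B$ is ramified at $q$, and $\mathcal L'' \oplus \ZZ_q = \cO_{B,q}$.

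In particular $\mathcal L'$ is independent of $k$, and $k\mathcal L$ is determined by one of the two isotropic lines in $\mathcal L'/q\mathcal L'^\vee$. The group $\cO_{B,q}^\times$ acts trivially on this plane. So there are at most two lattices $k\mathcal L$, and the stabiliser of each is a hyperspecial subgroup containing $\cO_{B,q}^\times$. It is therefore one of the two groups $U_q'$ of \S\ref{sect:inert}, modulo the centre.

\emph{At the primes of $S$}, the ratio $q_n/q_{n'}$ is the square of an element of $\ZZ_S^\times$ close to $1$. Multiplication by that element identifies the two quadratic spaces over $\QQ_S$, and preserves $\varphi_S$. By Witt's theorem, the algebra $B \otimes \QQ_S$, the double cosets, their volumes, the functions $\varphi_{k,S}$, and the levels at $S$ of the forms $f(\cdot\,k)$ can all be taken independent of $n$.

Passing from $J$ to $\bar J$ replaces $\varphi_{k,S}$ by a multiple of its average under $\SL_2(\ZZ_S)$. If $B$ is ramified at some $\ell \in S$, this average is zero: an invariant function is supported on the maximal lattice, and is invariant under translation by its strictly larger dual. So we may suppose that $B$ is the algebra of \S\ref{sect:inert}.

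In that case the invariant functions are spanned by characteristic functions of even self-dual lattices \cite[Theorem 1]{ES}. These lattices have the form $gM_2(\ZZ_S)g'^{-1}$, and for such a lattice the inner sum in \eqref{eq:unfold} is $\Theta(hg,hg')$. Finally, a fixed multiple of $f(\cdot\,k)$ is an $\cF$-form of fixed level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derived}]
By Lemma \ref{lem:tocurve}, Proposition \ref{prop:seesaw}, Lemma \ref{lem:DHRV} and Proposition \ref{prop:ss}, the element $\Lambda(\cD\theta)$ is negligible for each fixed $\Lambda$. The same holds for $\Lambda(k\cD\theta) = \Lambda(\cD k\theta)$, for $k \in \GSp_4(\ZZ/N)$.

Choose a fixed integral Hecke operator $T_\Pi$, supported away from $p$, which acts on $H^0(K,E)$ and $H^1(K,E)$ as a non-zero multiple of the projector onto $\Pi^K$. It commutes with $\cD$. The torsion in $H^*(K,\cO)$ has fixed exponent. So a fixed multiple of $\cD\theta$ lifts to a class in $H^1(K,\cO)$ whose image in $H^1(K,E)$ lies in $\Pi^K$. By Theorem \ref{thm:detect}, finitely many of the forms $\Lambda\circ k$ are jointly injective on $\Pi^K$. Hence this lift is divisible by $p^{n - O(1)}$ modulo torsion.
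\end{proof}

\section{First-order deformations}\label{sect:deform}

\subsection{Deforming the Yoshida lift}

Let $X_*$ be the cocharacter group of $T$, and $\Omega$ the Weyl group. As $q \equiv 1 \bmod p^n$, the Iwahori--Hecke algebra over $\cO_n$ is the group algebra $\cO_n[X_* \rtimes \Omega]$ (cf.~\cite{Ven}). The element $e_K = \sum_{w \in \Omega}w$ acts as the trace to level $K$ followed by pullback. The centre $\cO_n[X_*]^\Omega$ acts compatibly with the spherical Hecke algebra. The action of $X_*$ lifts to level $K_1$, so it commutes with cup-product by $\fS_\chi$.

Let $\bt: X_* \to \cO^\times$ be the character given by a diagonal conjugate of $r(\gamma)$. Its stabiliser in $\Omega$ is trivial, and the values $\bt(\mu')$ are the eigenvalues of $r(\gamma)$. Let $\fm$ be the kernel of $\bt$ on $\cO[X_*]^\Omega$. This ideal kills $\theta$ modulo $p^n$, and the algebra $\mathcal A = \cO[X_*]/\fm$ satisfies $\mathcal A \otimes E = \prod_{w \in \Omega}E$.

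Fix $P \in \cO[X_*]$ such that $\bt(P) \ne 0$ and $aP = \bt(a)P$ in $\mathcal A$ for all $a$. Then $\bt(wP) = 0$ for $w \ne 1$. Put
\begin{equation}\label{eq:chi0}
\chi_0 = \sum_{\mu'}\bt(\mu')\chi_{\mu'}, \qquad\text{so that}\qquad \langle\chi_0,\mu'\rangle = \bt(\mu') - \bt(\mu')^{-1}.
\end{equation}

\begin{proposition}\label{prop:deform}
After multiplying $P$ by a fixed power of $p$, there exists $\theta' \in H^0(K_1,\cO_n)$ such that $(a-1)\theta' = \log\chi_0(a)\cdot P\theta$ for all $a \in \Gamma_q$.
\end{proposition}

\begin{proof}
We first note that the pairing $(x,\chi) \mapsto \Tr^{K_0}_K(x \cup \fS_\chi)$ is $\Omega$-invariant. Indeed, let $s$ be a simple reflection, and $K_s$ the corresponding parahoric level. An element $x$ or $\fS_\chi$ fixed by $s$ comes from level $K_s$, and one negated by $s$ has trace zero to level $K_s$. By the projection formula, the two eigenspaces for $s$ are orthogonal to one another.

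So $a \otimes \chi \mapsto \Tr(a\theta \cup \fS_\chi)$ factors through the fixed module $(\mathcal A \otimes \mathcal X)_\Omega$. After inverting $p$, this module is identified with $\mathcal X \otimes E$ by
\[ a \otimes \chi \mapsto \sum_w\bt(wa)\,w\chi. \]
This map sends $\mu \otimes \chi_\mu$ to $2\chi_0$, and $P \otimes \chi_0$ to $\bt(P)\chi_0$. The element $\mu \in X_*$ acts on $\theta$ as translation by $\mu(q)$, because its inverse is the Siegel operator $U_q$. So $\mu \otimes \chi_\mu$ gives a unit multiple of $\cD\theta$. By Theorem \ref{thm:derived}, the class $o = P\theta \cup \fS_{\chi_0}$ therefore has negligible trace.

Now $\cO[X_*]$ acts on $o$ through $\bt$, and $\fm$ kills $wo$ for every $w$. Hence
\[ \bt(P)\,Pe_Ko = Pe_KPo = \sum_wP\cdot(wP)\cdot wo = \bt(P)^2\,o. \]
So the obstruction $o$ is itself negligible.
\end{proof}

\subsection{A derivation of the Hecke algebra}

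Let $\cH$ be the commutative $\cO$-algebra generated by the spherical Hecke operators away from $Npq$, and by the operators at level $K_1$ attached to the contracting elements of $T(\QQ_q)$ and their inverses. We extend $\lambda$ to the character by which $\cH$ acts on $P\theta$. For $h \in \cH$, the form
\[ d(h) = (h - \lambda(h))\theta' \]
is invariant under $\Gamma_q$, so it lies in $H^0(K_0,\cO_n)$. We have $d(hh') = h\,d(h') + \lambda(h')d(h)$.

Let $\mathcal N$ be the $\lambda$-eigenspace in $H^0(K,\cO)$. Choose a fixed spherical Hecke operator $T_\lambda$, with $\lambda(T_\lambda) \ne 0$, which maps $H^0(K,\cO_n)$ into $\mathcal N/p^n$ for all $n$. The map
\[ \pr = T_\lambda\circ\Tr^{K_0}_K\circ P: H^0(K_0,\cO_n) \to \mathcal N/p^n \]
satisfies $\pr(hx) = \lambda(h)\pr(x)$, and sends $P\theta$ to $\lambda(T_\lambda)\bt(P)^2\theta$. Let $\delta: \cH \to \cO_n$ be the composite of $\pr\circ\, d$ with a fixed linear form on $\mathcal N$ which is non-zero on $\theta$. Then $\delta$ is a derivation at $\lambda$, and
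\begin{equation}\label{eq:delta}
\delta(a) = c_0\log\chi_0(a) \qquad (a \in \Gamma_q),
\end{equation}
with $c_0 \ne 0$ fixed. We shall freely replace $\delta$ by fixed non-zero multiples.

\subsection{Deforming the Galois representation}

Let $s_q$ be the generator of the $p$-part of tame inertia at $q$, modulo $p^n$-th powers, which corresponds to $\log$.

\begin{theorem}\label{thm:kappa}
After passing to a subsequence, there are cocycles $\kappa_n: G_\QQ \to \mathfrak{sp}_4(\cO_n)$, unramified outside $Npq_n$, such that:
\begin{enumerate}[(i)]
\item $\kappa_n(s_q)$ converges to a non-zero multiple of $w_\gamma$;
\item $\kappa_n|_{G_{\QQ_p}}$ converges to a cocycle whose class lies in $H^1_{\mathrm f}(\QQ_p, \mathfrak{sp}_4(E))$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Construction.} Choose $k \ge n + 4$ with $k \equiv 2 \bmod (p-1)p^n$, so large that cusp forms of weight $k$ modulo $p^n$, of levels $K$, $K_0$ and $K_1$, lift to $\cO$. Let $S_k$ be the module of cusp forms of weight $k$ and level $K_1$ over $\cO$, and $\TT$ the image of $\cH$ in $\End(S_k)$. Multiplication by a power of the Hasse invariant gives an $\cH$-equivariant injection $j: H^0(K_1,\cO_n) \to S_k/p^n$, which preserves Fourier expansions.

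If $h$ maps to $0$ in $\TT$, then it kills $P\theta$ and $\theta'$. So $\lambda(h)$ is negligible, and hence so is $d(h)$. After rescaling, $\delta$ is therefore a derivation of $\TT$.

We use the following properties of the $4$-dimensional Galois representations $r_x$ attached to the eigensystems $x$ in $S_k$ (see \cite[\S\S2.7, 2.9]{BCGP}). They are unramified outside $Npq$, with the usual Frobenius polynomials. They are self-dual up to the twist by $\cyc^{3-2k}$ times the central character. If $r_x$ is irreducible, then it satisfies local-global compatibility at $q$; and it is crystalline at $p$, with Hodge numbers $0$, $k-2$, $k-1$, $2k-3$, and with Frobenius polynomial equal to the Hecke polynomial.

The traces of the $r_x$ form a pseudocharacter $\cT: G_\QQ \to \TT$, and $\tr r + \epsilon\,\delta\circ\cT$ is a first-order deformation of $\tr r$. Since $r \otimes E$ is absolutely irreducible, every such deformation comes from a representation after multiplying $\epsilon$ by a power of $p$ depending only on the image of $r$ \cite[\S2.2]{NT}. So, after rescaling, there is a cocycle $\kappa_n$ with values in $M_4(\cO_n)$ such that
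\[ \tr\left(\kappa_n(g)r(g)\right) = \delta(\cT(g)). \]
The centre acts through $(\ZZ/N)^\times \times \FF_q^\times$, and $\chi_0$ is trivial on the centre. So after rescaling, $\delta$ kills the similitude character. By self-duality, we can then replace $\kappa_n$ by its projection to $\mathfrak{sp}_4$ without changing these traces.

Fix $g_1, \dots, g_{16} \in G_\QQ$ whose images under $r$ span $M_4(E)$, and put $\mathfrak g = \det(\cT(g_ig_j))$. This element vanishes at every $x$ with $r_x$ reducible, while its value for $r$ is fixed and non-zero.

\emph{Proof of (i).} For $g$ in the Weil group at $q$, corresponding to $a \in \QQ_q^\times$, local-global compatibility gives
\[ \mathfrak g\cdot\Big(\cT(g) - \sum_{\mu'}[\mu'(a)]\Big) = 0 \quad\text{in } \TT, \]
where $[\mu'(a)]$ is the operator attached to $\mu'(a) \in T(\QQ_q)$, normalised by a power of $q$. Applying $\delta$, and using \eqref{eq:chi0} and \eqref{eq:delta}, we obtain
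\[ \tr\left(\kappa_n(s_q)r(\gamma)^i\right) = \pm c_0\sum_{\mu'}\bt(\mu')^i\left(\bt(\mu') - \bt(\mu')^{-1}\right) = \pm c_0\tr\left(w_\gamma r(\gamma)^i\right) \]
up to negligible terms, with a sign independent of $i$. Since $q \equiv 1 \bmod p^n$, the matrix $\kappa_n(s_q)$ commutes with $r(\gamma)$. As $r(\gamma)$ has distinct eigenvalues, $\kappa_n(s_q) \mp c_0w_\gamma$ is negligible.

\emph{Proof of (ii).} Let $\phi \in G_{\QQ_p}$ be a geometric Frobenius element with $\cyc(\phi) = 1$. By ordinarity \cite{Wil}, $r|_{G_{\QQ_p}}$ has an unramified subrepresentation of dimension $2$. The eigenvalues of $\phi$ on it are the two unit roots $\alpha, \beta$ of the Hecke polynomial of $\Pi_p$. They are distinct: this is part of (H2) if $p$ is split, and $\beta = -\alpha$ if $p$ is inert. They have complex absolute value $\sqrt p$, so the eigenvalues $\alpha, \beta, \alpha^{-1}, \beta^{-1}$ of $r(\phi)$ are distinct.

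Let $U$ be the operator $T_p$ on $S_k$, and $e_U$ its ordinary projector. Modulo $p^{k-2}$, it acts on Fourier expansions as the Siegel operator $U_p$, and the Hecke polynomial at $p$ is $X^3(X - U)$.

\smallskip
\emph{Claim. Suppose $C \in \TT[Y]$ is such that $C(U)e_U = 0$ on $S_k/p^n$, and $\lambda(C)$ is negligible. Then $\delta(C)(\alpha)$ is negligible.}

\smallskip
Lift the coefficients $C_i$ of $C$ to $\cH$, and put $x_i = \pr d(C_i) \in \mathcal N/p^n$. Applying $C(U)e_U$ to $j(\theta')$ shows that $e_U\sum U^ij(d(C_i))$ is negligible. The operator $\pr$ is also defined in weight $k$, where it commutes with $U$. So $e_U\sum U^ij(x_i)$ is negligible.

Now apply $Q_\alpha(U)$, where $Q_\alpha$ is the Hecke polynomial of $\Pi_p$ divided by $X - \alpha$. On Fourier expansions, this sends each form in $\mathcal N$ to its $\alpha$-stabilisation, on which $U_p = \alpha$. So the $\alpha$-stabilisation of $\sum\alpha^ix_i$ is negligible. The parameter of $\Pi_p$ is regular and tempered, so Macdonald's formula shows that $\alpha$-stabilisation is injective on the fixed module $\mathcal N$. Hence $\sum\alpha^ix_i$ is negligible, which proves the claim.

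\smallskip
Let $C_1 \in \TT[Y]$ be the characteristic polynomial of $\phi$, and put $Q(X,Y) = (C_1(X) - C_1(Y))/(X - Y)$. For $s$ in the inertia group at $p$, and $1 \le i \le 16$, put
\[ C_2(Y) = \cT\left(g_i(s-1)Q(\phi,Y)\right). \]
Suppose $x$ is an eigensystem in $e_US_k$ with $r_x$ irreducible. By weak admissibility, $r_x|_{G_{\QQ_p}}$ contains an unramified line, on which $\phi$ acts by the unit root $\alpha_x$ of the Hecke polynomial. The image of $Q(r_x(\phi),\alpha_x)$ lies in this line: it lies in the $\alpha_x$-eigenspace, and is zero if that eigenspace is not a line. So $C_1$ and $C_2$ vanish at $\alpha_x$. By Hensel's lemma, the $\alpha_x$ are the eigenvalues of a Hecke operator on $e_US_k$ which is congruent to $U$ modulo $p^n$. Hence $\mathfrak gC_1(U)e_U$ and $\mathfrak gC_2(U)e_U$ vanish on $S_k/p^n$.

The corresponding polynomials for $r$ itself have the form $(Y - \alpha)B_1(Y)$ and $(Y - \alpha)B_2(Y)$, with $B_1(\alpha) \ne 0$. The claim applies to $C = \mathfrak g(B_1C_2 - B_2C_1)$, and shows that
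\begin{equation}\label{eq:ord}
B_1(\alpha)\,\delta(C_2)(\alpha) - B_2(\alpha)\,\delta(C_1)(\alpha) \quad\text{is negligible.}
\end{equation}

Since $G_{\QQ_p}$ is topologically finitely generated, we can pass to a subsequence along which $\kappa_n|_{G_{\QQ_p}}$ and the $\kappa_n(g_i)$ converge. Let $\tilde r: G_{\QQ_p} \to \GSp_4(E[\epsilon])$ be the resulting deformation, and $\tilde\alpha$ the eigenvalue of $\tilde r(\phi)$ lifting $\alpha$. In the limit, \eqref{eq:ord} says that $C_2$ vanishes at the root $\tilde\alpha$ of $C_1$. This holds for all $i$, so
\[ (\tilde r(s) - 1)\,Q(\tilde r(\phi),\tilde\alpha) = 0. \]
Thus inertia acts trivially on the $\tilde\alpha$-eigenline of $\tilde r(\phi)$. The same argument applies to $\beta$.

These two eigenlines span an unramified subrepresentation, free of rank $2$. It is isotropic because $\alpha\beta \ne 1$, so the quotient is the twist of an unramified representation by $\cyc^{-1}$. Hence $\tilde r$ is ordinary, and therefore de Rham. Its class lies in $H^1_{\mathrm g}(\QQ_p,\mathfrak{sp}_4(E))$. This group equals $H^1_{\mathrm f}$, since $\mathfrak{sp}_4$ is crystalline and pure of weight $0$ \cite[\S3.8]{BK}.
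\end{proof}

\section{The Selmer group}

\subsection{Global duality}

\begin{proposition}\label{prop:key}
If $\cZ$ vanishes at a regular element $\gamma$, then so does $H^1_{\mathrm f}(\QQ, M^*)$.
\end{proposition}

\begin{proof}
Let $c$ be a class in the Selmer group. For $\ell \ne p$ we have $H^0(\QQ_\ell, M^*) = 0$, as $\pi$ is tempered, and hence $H^1_{\mathrm f}(\QQ_\ell, M^*) = 0$. After scaling, we may therefore suppose that $c$ is integral and is locally trivial at the primes dividing $N$.

Let $\kappa_n^W$ be the projection to $W$ of the cocycle of Theorem \ref{thm:kappa}. The sum of the local invariants of $\kappa_n^W \cup c$ is zero, and only $p$ and $q_n$ contribute. The invariant at $p$ tends to $0$, because the two $H^1_{\mathrm f}$ subspaces are orthogonal. The invariant at $q_n$ is a unit multiple of $\langle\kappa_n^W(s_q), c(\Frob_q)\rangle$, and this tends to a non-zero multiple of $\langle w_\gamma, c(\gamma)\rangle$. So $c$ vanishes at $\gamma$.
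\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
Both $\cZ$ and the Selmer group are defined over $E_0$. So Lemma \ref{lem:cheb} and Proposition \ref{prop:key} show that $H^1_{\mathrm f}(\QQ, M^*) \subseteq \cZ$.

The Hodge--Tate weights of $M^*$ are $0, 1, 1, 2$, and complex conjugation fixes a subspace of dimension $2$. Poitou--Tate duality therefore gives
\[ \dim H^1_{\mathrm f}(\QQ, M^*) - \dim H^1_{\mathrm f}(\QQ, W) = 3 - 2 = 1. \]
On the other hand, $\dim\cZ \le 1$ by Proposition \ref{prop:multone}. Hence $\cZ = H^1_{\mathrm f}(\QQ, M^*)$ is a line.

Finally, $\pi_f$ is generated by the vector corresponding to $\cF'$. So each $z(x,u)$ is a linear combination of regulators of classes on $Y_1(\fN')$, obtained by pushing forward translates of $\iota_*(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $\cZ \ne 0$, the class $z_0$ of Proposition \ref{prop:multone} is non-zero. So $z(x,u) = 0$ if and only if $\reg(x,u) = 0$.

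Take $x$ to be the vector corresponding to $\cF'$. The Asai--Flach class is defined using the Siegel unit $g_{0,1/N_0}$, where $N_0\ZZ = \fN' \cap \ZZ$. As $\cF'$ has trivial character, we may replace this unit by the product $u$ of its translates under the diamond operators, which lies in $\cU$. So $\AF^{[\cF',0]}_{\et}$ is a non-zero multiple of $z(x,u)$. By \cite[\S5.3]{LLZ}, $\reg(x,u)$ is a non-zero multiple of $\frac{d}{ds}L^{\imp}_{\Asai}(\cF',s)|_{s=1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Under the hypothesis on $\fN$, the imprimitive and primitive Asai $L$-functions of $\cF$ agree. The latter has a simple zero at $s = 1$ \cite[\S5.1]{LLZ}, so Theorem \ref{thmA} applies.

Suppose $p$ is split, and let $\cF'$ be the ordinary $p$-stabilisation. Passing to $\cF'$ multiplies the derivative at $s = 1$ by
\[ \left(1 - \tfrac\alpha\beta\right)\left(1 - \tfrac\beta\alpha\right)\left(1 - \tfrac{p}{\alpha\beta}\right) \ne 0, \]
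so $\AF^{[\cF',0]}_{\et} \ne 0$. By \cite[\S9.1]{LLZ}, the Iwasawa class with auxiliary integer $c > 1$ specialises at the trivial character to $(c^2 - 1)(1 - \tfrac1{\alpha\beta})\AF^{[\cF',0]}_{\et}$, which is non-zero.
\end{proof}

\end{document}
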